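\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ap}{\mathbb{A}_f^p}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\f}{\mathfrak{f}}
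\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\tT}{\widetilde{\mathscr{T}}}

\begin{document}
\title{The Andr\'e--Oort problem modulo $p$ beyond the ordinary locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Zariski closures of families of special subvarieties of the Siegel modular variety in characteristic $p$, for every $p$ and every Newton polygon. We show that a subvariety containing a dense set of special subvarieties through the supersingular locus is stable under the Hecke correspondences of its own monodromy group, with bounds polynomial in its degree. If the special subvarieties are strongly special, then it comes from a Shimura subvariety up to isogeny. Without that assumption the last conclusion fails, already in the almost ordinary locus.
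\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At an ordinary point, Serre--Tate coordinates turn a Shimura subvariety into a union of translates of formal subtori \cite{No}. Shankar and Zhou \cite{SZ} found the corresponding structure at a $\mu$-ordinary point of a Shimura variety of Hodge type, and showed that CM points are dense in its formal neighbourhood. Behind such results stands a converse question: can the reductions of Shimura subvarieties be recognized from the special subvarieties they contain? In characteristic zero this is the Andr\'e--Oort problem. Every abelian variety over $\overline{\mathbb F}_p$ has complex multiplication, so in characteristic $p$ one asks about special subvarieties of positive dimension. We study this question with no assumption on the Newton polygon.

Let $p$ be any prime and $k=\overline{\mathbb F}_p$. Let $S/k$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $n$ structure, where $n\geq3$ is prime to $p$. Subvarieties are closed and irreducible. Degrees and hypersurfaces refer to a fixed projective embedding of the minimal compactification by a power of the Hodge bundle. The letter $c$ denotes a positive constant which depends only on these data and may change from line to line.

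Put $G=\Sp_{2g}$. The group $G(\Ap)$ acts on the prime-to-$p$ tower $\pi:\tS\to S$. For a subvariety $Y\subset S$, choose an irreducible component $\tY$ of $\pi^{-1}(Y)$, and let $\m_\ell(\tY)\subset\Lie G_{\Q_\ell}$ be the Lie algebra of the geometric $\ell$-adic monodromy group of $Y$. We call $Y$ \emph{homogeneous} if, for some $\ell\neq p$, this algebra is spanned by nilpotent elements $N$ such that $\exp(\Q_\ell N)$ preserves $\tY$.

The \emph{special} subvarieties of $S$ are defined in \S6. They include the irreducible components of the reduction of any Shimura subvariety, with arbitrary level at $p$, and those of its intersections with closed Newton strata and with closures of central leaves. They are all homogeneous (Proposition \ref{specialhom}). Our main theorem is the following.

\begin{thm}\label{main}
Let $X\subset S$ be a subvariety.
\begin{enumerate}
\item There is a hypersurface $D\not\supset X$ of degree at most $(2\deg X)^c$ with the following property. If $X$ contains a homogeneous subvariety which meets the supersingular locus and is not contained in $D$, then $X$ is homogeneous.
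\item Among the homogeneous subvarieties of $X$ which meet the supersingular locus, only finitely many are maximal. The sum of their degrees is at most $(2\deg X)^c$.
\item If $X$ is homogeneous and meets the supersingular locus, there are a semisimple group $L$ over $\Q$ and an embedding $L_{\Ap}\subset G_{\Ap}$ such that $L^{\scn}(\Ap)$ preserves $\tX$ and $\m_\ell(\tX)=\Lie L_{\Q_\ell}$ for all $\ell\neq p$.
\end{enumerate}
\end{thm}

Here $L^{\scn}$ is the simply connected cover. It remains to decide when $X$ comes from characteristic zero. A special subvariety is \emph{strongly special} if it comes from a Shimura subvariety whose generic Mumford--Tate group is $H=\Gm\cdot H^{\der}$, and its monodromy algebra is all of $\Lie H^{\der}$.

\begin{thm}\label{shimura}
Suppose that $X$ contains a Zariski dense set of strongly special subvarieties, each meeting the supersingular locus. Then there is a Shimura subvariety $\cS'$, with generic Mumford--Tate group $H'=\Gm\cdot H'^{\der}$, such that $\m_\ell(\tX)=\Lie H'^{\der}_{\Q_\ell}$ and the geometric generic point of $X$ is $p$-power isogenous to a point of the reduction of $\cS'$. If $X$ is generically contained in a central leaf, then $X$ is itself strongly special.
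\end{thm}

The last assertion applies when $X$ is generically contained in the $\mu$-ordinary locus of a Shimura variety of Hodge type with good reduction. For special subvarieties in general, homogeneity cannot be upgraded in this way.

\begin{thm}\label{counter}
Let $g=9$ and let $p$ be arbitrary. There is a subvariety $X\subset S$ of generic $p$-rank $8$ which contains a Zariski dense set of special curves through a supersingular point, and whose geometric generic point is not isogenous to that of any special subvariety.
\end{thm}

We do not settle the problem completely for special subvarieties which avoid the supersingular locus. For these, Theorem \ref{oneprime} and Corollary \ref{noss} produce Hecke symmetries of the Zariski closure, under a condition at one auxiliary prime which is automatic when there are no factors of type $A$.

\subsection{Past results and related work}
In characteristic zero, Clozel and Ullmo \cite{CU} treated strongly special subvarieties by ergodic theory. Daw \cite{Daw} gave a proof by intersecting with Hecke translates, following the method of Edixhoven and Klingler--Yafaev \cite{KY}. We use that method too. The idea of finding a good auxiliary prime of logarithmic size also appears in \cite{EMMV}.

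In characteristic $p$, Jiang \cite{Ji} formulated a geometric Andr\'e--Oort conjecture for the ordinary locus. He deduced it from a Mumford--Tate conjecture in characteristic $p$, and proved many cases. Grammatica \cite{Gr} studies linear subvarieties of central leaves as a step beyond the ordinary case. Hecke orbits of the full group are the subject of \cite{Ch1} and \cite{DvH}.

The local stabilizer principle of \S4 is due to Chai \cite{Ch1}. Proposition \ref{specialhom} is a variant of the monodromy theorems in \cite{Ch2} and \cite{vHX}. The lift used for Theorem \ref{shimura} is the one that Caraiani and Scholze \cite[\S4.3]{CS} use for Igusa varieties, and the Hodge loci in that proof are close to Jiang's crystalline Hodge loci. Endomorphism algebras and monodromy groups which occur only in characteristic $p$ were found by Oort \cite{Oo1} and B\"ultel \cite{Bu}. The point of Theorem \ref{counter} is that they arise from closures of special curves.

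\subsection{Outline of the proof}
Theorem \ref{main} has three ingredients.
\begin{enumerate}
\item A volume estimate. It shows that a subvariety of $X$ which is stable under a unipotent subgroup of $G(\Q_\ell)$ lies in a subvariety of $X$ with the same symmetry and of degree at most $(\ell\deg X)^c$.
\item Serre--Tate theory at a supersingular point. Together with strong approximation, it spreads a symmetry at one prime to the adelic points of a semisimple $\Q$-group.
\item A bound, polynomial in the degree, for the product of the primes at which a simple factor of this group is anisotropic.
\end{enumerate}
The third is needed because the groups attached to a sequence of special subvarieties may eventually be anisotropic at any given prime. Suppose that a subvariety of $X$ has a symmetry which $X$ lacks, and take the least prime $\ell$ at which this happens. By (1) and (3), the product of the primes below $\ell$ is at most $(\ell\deg X)^c$. So $\ell$ is bounded, and (1) confines the subvariety to a hypersurface.

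\subsection{Organization of the paper}
In \S2 we describe the Hecke stabilizer of a subvariety. The volume estimate is proved in \S3, and the other two ingredients in \S4. We prove Theorem \ref{main} in \S5, and Theorems \ref{shimura} and \ref{counter} in \S6.

\section{Hecke symmetries of subvarieties}

In this section we attach to a subvariety the part of its monodromy algebra which acts on it by Hecke correspondences.

\subsection{}
Let $V=\Q^{2g}$ with its standard symplectic form, and fix a trivialization of the prime-to-$p$ roots of unity in $k$. The scheme $\tS$ classifies triples $(A,\lambda,\eta)$ up to prime-to-$p$ quasi-isogeny, where $\lambda$ is a prime-to-$p$ quasi-polarization and $\eta:V\otimes\Ap\to V^p(A)$ is a symplectic isomorphism. The group $G(\Ap)$ acts on the right. The map $\pi$ is a pro-\'etale torsor under the principal congruence subgroup $K$ of level $n$.

A \emph{sheet} is an irreducible closed subset $\tY\subset\tS$. We always write $Y=\pi(\tY)$. The sheets with image $Y$ are the irreducible components of $\pi^{-1}(Y)$, and $K$ permutes them transitively. Let $\Sigma(\tY)\subset G(\Ap)$ be the stabilizer of $\tY$, which is a closed subgroup. The group $\Pi(\tY)=\Sigma(\tY)\cap K$ is the monodromy group of the normalization of $Y$.

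For $\ty\in\tY$, the completed local rings at the images of $\ty$ in the tower are all identified. The \emph{branches} of $\tY$ at $\ty$ are the formal branches of $Y$ which lie on the image of $\tY$ at every finite level. They form a nonempty finite set.

\begin{lemma}\label{sheets}
\begin{enumerate}
\item Two sheets with a common branch at a point are equal. In particular, only finitely many sheets over $Y$ pass through a given point.
\item If $\tZ\subset\tY$ are sheets, then $\Pi(\tY)$ contains an open subgroup of $\Pi(\tZ)$.
\item Let $\Sigma=\Sigma(\tY)$, with a Haar measure. For $h\in G(\Ap)$ we have
\[
\deg Y\cdot\vol(\Sigma\cap K)=\deg\pi(\tY h)\cdot\vol(\Sigma\cap hKh^{-1}).
\]
In particular $\deg\pi(\tY h)\leq[K:K\cap hKh^{-1}]\deg Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
A branch is Zariski dense in the image of its sheet at each level, which gives (1). For (2), the group $\Pi(\tZ)$ permutes the finitely many sheets over $Y$ which contain $\tZ$.

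For (3), put $K'=K\cap hKh^{-1}$. The two maps $\tS/K'\to S$ extend to finite maps of minimal compactifications which preserve the Hodge bundle \cite[V.2]{FC}. They send the image of $\tY$ onto $Y$ and $\pi(\tY h)$, with degrees $[\Sigma\cap K:\Sigma\cap K']$ and $[\Sigma\cap hKh^{-1}:\Sigma\cap K']$. Now apply the projection formula.
\end{proof}

\subsection{}\label{monodromy}
Let $\ell\neq p$. The algebra $\m_\ell(\tY)$ is the Lie algebra of the projection of $\Pi(\tY)$ to $G(\Q_\ell)$. It is semisimple \cite[3.4.13]{De2}.

We will use the following independence result \cite{DA}. For an abelian scheme over a smooth connected $k$-variety, the dimension of the geometric monodromy group is the same for all the $\ell$-adic sheaves and for the overconvergent $F$-isocrystal. So is the dimension of its invariants in any tensor construction.

\begin{definition}
Let $\f_\ell(\tY)$ be the span of the nilpotent $N\in\Lie G_{\Q_\ell}$ with $\exp(\Q_\ell N)\subset\Sigma(\tY)$. Here $G(\Q_\ell)$ is embedded in $G(\Ap)$ with trivial components away from $\ell$.
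\end{definition}

Thus $Y$ is homogeneous exactly when $\f_\ell(\tY)=\m_\ell(\tY)$ for some $\ell$.

\begin{lemma}\label{structure}
Write $\Sigma,\Pi,\m,\f$ for the objects attached to $\tY$ and $\ell$.
\begin{enumerate}
\item The Lie algebra of $\Sigma\cap G(\Q_\ell)$ is $\m$. In particular $\Sigma$ normalizes $\m$.
\item There is a decomposition $\m=\f\oplus\f'$ into $\Sigma$-stable ideals, and $\Sigma$ acts on $\f'$ through a bounded group.
\item If $N\in\f$ is nilpotent, then $\exp(\Q_\ell N)\subset\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_\ell$ be the projection of $\Pi$ to $G(\Q_\ell)$. The Lie group $\Pi_\ell/(\Pi\cap G(\Q_\ell))$ is a quotient of a closed subgroup of $\prod_{q\neq\ell}\GL_{2g}(\Z_q)$. An open pro-$\ell$ subgroup of it is therefore the image of a pro-$\ell$ subgroup of this product. Pro-$\ell$ subgroups of $\GL_{2g}(\Z_q)$ are finite, so by Jordan's theorem they satisfy a law $[a^e,b^e]=1$ with $e$ independent of $q$. Hence our Lie group has abelian Lie algebra. That algebra is a quotient of $\m$, so it is zero. This proves (1).

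Let $\m_1$ be a simple factor of $\m$, and let $\Omega\subset\Aut(\m_1)$ be the image of its stabilizer in $\Sigma$. It is open by (1). If $\Omega$ is bounded, then every $N$ in the definition of $\f$ has zero component in $\m_1$.

Suppose that $\Omega$ is unbounded. Then $\m_1$ is isotropic, hence spanned by nilpotent elements. By a theorem of Tits \cite{Pr}, an unbounded open subgroup of a simple group over a local field contains all unipotent one-parameter subgroups. By Jacobson--Morozov, $\Omega$ therefore multiplies any nilpotent $N\in\m_1$ by arbitrarily large scalars. Since $\exp(tN)\in\Sigma$ for small $t$, the same holds for all $t$. So $\f$ is the sum of the factors with unbounded $\Omega$, and (2) and (3) follow.
\end{proof}

We also record a form of the Borel density theorem.

\begin{lemma}\label{borel}
Let $J\subset F$ be reductive groups over $\Q_\ell$, and let $N\in\Lie F$ be nilpotent. If $\exp(\Q_\ell N)\subset J(\Q_\ell)C$ for a compact set $C$, then $N\in\Lie J$.
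\end{lemma}

\begin{proof}
The quotient $J\backslash F$ is affine. A regular function on it restricts to a bounded, hence constant, polynomial on $\exp(\Q_\ell N)$.
\end{proof}

\section{Degree bounds at a single prime}

In this section $\ell\neq p$ is a prime and $\tX$ is any sheet. Our constants do not depend on $\ell$. We write $\|\cdot\|$ for the largest $\ell$-adic absolute value of a matrix entry.

\subsection{}
Let $N$ be nilpotent with $\|N\|=\ell^m$, where $m\geq0$. The exponential and logarithm series terminate. Hence $\|\exp(tN)\|\leq\ell^{c(m+1)}$ for $t\in\Z_\ell$, and $\exp(tN)\in K$ implies $\|tN\|\leq\ell^c$. It follows that
\begin{equation}\label{cosets}
\#\{\exp(tN)K:t\in\Z_\ell\}\geq\ell^{m-c}.
\end{equation}

\begin{prop}\label{volume}
Let $\f'$ be the complement of $\f_\ell(\tX)$ in $\m_\ell(\tX)$, and let $N\in\f'$ be nilpotent with $\|N\|=\ell^m$. If $\pi(\tX\exp(tN))=X$ for all $t\in\Z_\ell$, then $\ell^m\leq\ell^c\deg X$.
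\end{prop}

\begin{proof}
Write $\Sigma=\Sigma(\tX)$ and $\Pi=\Pi(\tX)$. Let $F'\subset G_{\Q_\ell}$ be the connected semisimple group with Lie algebra $\f'$, and put $\Sigma'=\Sigma\cap F'(\Q_\ell)K$. If $f\kappa\in\Sigma$ with $f\in F'(\Q_\ell)$ and $\kappa\in K$, then $\kappa$ normalizes $F'$. So $\Sigma'$ is a group, and it is open in $\Sigma$. By Lemma \ref{structure}(2), the elements $f$ which occur act boundedly on $\f'$, so they form a bounded set. Thus $\Sigma'$ is compact.

By hypothesis each coset $\exp(tN)K$ with $t\in\Z_\ell$ meets $\Sigma$, and hence meets $\Sigma'$. So $[\Sigma':\Pi]\geq\ell^{m-c}$ by \eqref{cosets}.

The compact group $\Sigma'$ preserves a lattice $\Lambda\subset V_{\Q_\ell}$ with $\ell\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. Choose $h\in G(\Q_\ell)$ with $\Lambda\subset h\Z_\ell^{2g}\subset\Lambda^\vee$. The components of $\Sigma'$ away from $\ell$ lie in $K$, so $[\Sigma':\Sigma'\cap hKh^{-1}]\leq\ell^c$. Lemma \ref{sheets}(3) now gives
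\[
\deg X\cdot\vol(\Pi)\geq\vol(\Sigma\cap hKh^{-1})\geq\ell^{-c}\vol(\Sigma')\geq\ell^{m-c}\vol(\Pi).\qedhere
\]
\end{proof}

\begin{thm}\label{oneprime}
There is a hypersurface $D_\ell\not\supset X$ of degree at most $(\ell\deg X)^c$ such that every sheet $\tZ\subset\tX$ with $Z\not\subset D_\ell$ satisfies $\f_\ell(\tZ)\subset\f_\ell(\tX)$.
\end{thm}

\begin{proof}
Let $m$ be the least integer violating the inequality of Proposition \ref{volume}. Consider the varieties $\pi(\tX h)$, where $h\in G(\Q_\ell)$ and $\|h\|\leq\ell^{c(m+1)}$. They have the same dimension as $X$. Their number and, by Lemma \ref{sheets}(3), their degrees are at most $(\ell\deg X)^c$. Each one other than $X$ lies in a hypersurface of no larger degree which does not contain $X$. Let $D_\ell$ be the union of these hypersurfaces.

Suppose that $N\in\f_\ell(\tZ)$ is nilpotent and not in $\f_\ell(\tX)$. By Lemma \ref{sheets}(2) it lies in $\m_\ell(\tX)$. Write $N=N_0+N'$, with commuting nilpotent $N_0\in\f_\ell(\tX)$ and $N'\in\f'$. Since $N'\neq0$, we may rescale so that $\|N'\|=\ell^m$. By Proposition \ref{volume}, there is $t\in\Z_\ell$ with $\pi(\tX\exp(tN'))\neq X$. But
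\[
\tZ=\tZ\exp(tN)\subset\tX\exp(tN_0)\exp(tN')=\tX\exp(tN'),
\]
so $Z\subset D_\ell$.
\end{proof}

\begin{cor}\label{descent}
For any sheet $\tZ\subset\tX$ there is a sheet $\tY$ with $\tZ\subset\tY\subset\tX$ such that $\f_\ell(\tZ)\subset\f_\ell(\tY)$ and $\deg Y\leq(\ell\deg X)^c$.
\end{cor}

\begin{proof}
If $\tY=\tX$ does not work, then $Z\subset D_\ell$. At each finite level, intersect the image of $\tX$ with the pullback of $D_\ell$, and consider the components containing the image of $\tZ$. They have codimension one, and form an inverse system of nonempty finite sets. So there is a sheet between $\tZ$ and $\tX$ whose image is a component of $X\cap D_\ell$. Its degree is at most $(\ell\deg X)^c$ by B\'ezout's theorem. Replace $\tX$ by this sheet and repeat. The process stops after at most $\dim S$ steps.
\end{proof}

\section{Deformation theory at a supersingular point}

In this section we show that the algebras $\f_\ell$ of a sheet through a supersingular point come from one group over $\Q$, and we bound the primes at which that group is anisotropic.

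\subsection{}
Let $\ty=(A,\lambda,\eta)\in\tS(k)$ be supersingular, and let $I$ be the $\Q$-group of self-quasi-isogenies of $A$ preserving $\lambda$. Then $I(\R)$ is compact, and by Tate's theorem $\eta$ identifies $I_{\Ap}$ with $G_{\Ap}$. The group $U=\Aut(A[p^\infty],\lambda)$ is compact and open in $I(\Q_p)$. The stabilizer of $\ty$ is the discrete subgroup $\Gamma=I(\Q)\cap U$ of $G(\Ap)$.

By the Serre--Tate theorem, the formal neighbourhood of $\ty$ is the deformation space of $(A[p^\infty],\lambda)$. So the action of $\Gamma$ on it extends to a continuous action of $U$.

The Hecke orbit $\pi(\ty G(\Ap))$ has at most $c$ elements. Indeed, $A$ is a quotient of a superspecial abelian variety by a subgroup scheme of bounded $p$-power order \cite[\S1]{LO}. So the points of the orbit are quotients of superspecial varieties with a polarization of bounded degree, and there are finitely many of those. On each, the kernel is determined up to automorphisms of the $p$-divisible group, which act on the $p^c$-torsion through a group of bounded order.

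Let $\tY$ be a sheet through $\ty$. Write $\Sigma=\Sigma(\tY)$, $\Pi=\Pi(\tY)$ and $\Gamma_Y=\Gamma\cap\Sigma$.

\begin{lemma}\label{lattice}
\begin{enumerate}
\item There is a closed subgroup $U_Y\subset U$ with $\Gamma_Y=\Gamma\cap U_Y$.
\item The set $\Gamma_Y\backslash\Sigma/\Pi$ has at most $c\deg Y$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_Y$ be the stabilizer of the union of the branches of $\tY$ at $\ty$. Then (1) follows from Lemma \ref{sheets}(1).

For $\sigma\in\Sigma$, the branches of $\tY$ at $\ty\sigma$ are branches of $Y$ at $\pi(\ty\sigma)$. Suppose that $\sigma$ and $\sigma'$ give the same point and a common branch. Then $\ty\sigma'=\ty\sigma\kappa$ with $\kappa\in K$, and the sheets $\tY\kappa$ and $\tY$ share a branch. Hence $\kappa\in\Pi$ and $\sigma\kappa\sigma'^{-1}\in\Gamma_Y$. There are at most $c$ possible points, and $Y$ has at most $\deg Y$ branches at each.
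\end{proof}

\begin{prop}\label{arith}
There is a connected semisimple $\Q$-subgroup $L=L(\tY)$ of $I$, normalized by $\Gamma_Y$, such that $\Sigma$ contains the image of $L^{\scn}(\Ap)$ and, for every $\ell\neq p$, the algebra $\f_\ell(\tY)$ is the sum of the isotropic simple factors of $\Lie L_{\Q_\ell}$.
\end{prop}

\begin{proof}
Let $J$ be the Zariski closure of $\Gamma_Y$ in $I$. It is reductive because $J(\R)$ is compact. By Lemmas \ref{lattice}(2) and \ref{borel}, we have $\f_\ell(\tY)\subset\Lie J_{\Q_\ell}$. This semisimple subalgebra is normalized by $\Gamma_Y$, so it is an ideal. Let $L$ be the product of those $\Q$-simple factors $L_1$ of $(J^\circ)^{\der}$ for which $\Lie L_{1,\Q_\ell}\cap\f_\ell(\tY)\neq0$ for some $\ell$.

Fix such an $L_1$ and $\ell$. The closure of $\Gamma_Y$ in $U$ is a $p$-adic Lie group which is Zariski dense in $J_{\Q_p}$. A linear Lie algebra contains the derived algebra of its algebraic hull, by Chevalley's theorem. So some compact open subgroup $U_1\subset L_1^{\scn}(\Q_p)$ maps into $U_Y$. By Lemma \ref{lattice}(1), $\Sigma$ contains the image of $\Gamma_1=L_1^{\scn}(\Q)\cap U_1$.

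The group $\Sigma$ also contains the image of $F(\Q_\ell)$ for an isotropic simple factor $F$ of $L^{\scn}_{1,\Q_\ell}$, since $F(\Q_\ell)$ is generated by unipotent elements. By strong approximation \cite[Theorems 7.6 and 7.12]{PR}, the product $L_1^{\scn}(\Q)F(\Q_\ell)$ is dense in $L_1^{\scn}(\mathbb A_f)$. Hence $\Gamma_1F(\Q_\ell)$ is dense in $L_1^{\scn}(\Ap)$. As $\Sigma$ is closed, it contains the image of $L^{\scn}(\Ap)$.

For every $\ell\neq p$, it follows that $\f_\ell(\tY)$ contains all nilpotent elements of $\Lie L_{\Q_\ell}$. It is contained in $\Lie L_{\Q_\ell}$ by construction, so it is their span.
\end{proof}

\subsection{}
We now come to the quantitative statement.

\begin{prop}\label{aniso}
Let $L_1$ be a $\Q$-simple factor of $L(\tY)$ which is isotropic at $\ell\neq p$. Then the product of the primes $q\neq p$ at which $L_1$ is anisotropic is at most $(\ell\deg Y)^c$.
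\end{prop}

\begin{proof}
Let $\fl$ be the sum of the $\Gamma_Y$-conjugates of $\Lie L_1$. It is an ideal of $\Lie L$, and it is anisotropic at the same primes as $L_1$. We will construct a small nonzero rational number divisible by all these primes.

\emph{Step 1: many small elements.} Choose a nilpotent $N\in\fl_{\Q_\ell}$ with $\|N\|=\ell^m$, where $m$ is to be determined. By \eqref{cosets} and Lemma \ref{lattice}(2), there are $r\geq\ell^{m-c}/\deg Y$ elements $\exp(t_iN)$, with $t_i\in\Z_\ell$, which are distinct modulo $K$ and lie in one double coset. This gives $r$ distinct elements
\[
\gamma_i=\exp(t_iN)\,\kappa_i\,\exp(-t_1N)\in\Gamma_Y,\qquad\kappa_i\in\Pi.
\]
They satisfy $\|\gamma_i^{\pm1}\|\leq\ell^{c(m+1)}$. Let $\Delta$ be the group they generate. Its elements are integral at all primes other than $\ell$, and their complex eigenvalues have modulus one.

Let $F\subset G_{\Q_\ell}$ be the connected group with Lie algebra $\fl_{\Q_\ell}$. Each $\kappa_i$ normalizes $F$, so $\Delta$ lies in the product of $F(\Q_\ell)$ with the normalizer of $F$ in $K$. The kernel of the action of $\Delta$ on $\fl$ is therefore bounded in $G(\Ap)$. It is also discrete, so it is finite.

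\emph{Step 2: for suitable $m$, the group $\Delta$ is not virtually abelian.} Suppose that it is. Embed $\End^0(A)$ in $M_d(\Q)$, where $d=4g^2$. The identity component $T$ of the Zariski closure of $\Delta$ is a torus, and $\Delta\cap T$ spans a commutative semisimple algebra $B$.

The subgroup $\Delta_1\subset\Delta$ centralizing $B$ has index at most $d!$. It acts by conjugation on the centralizer of $B$ in $M_d(\Q)$ through a finite group, whose order is bounded by Minkowski's theorem. The kernel of this action lies in the centre of that centralizer, which is $B$. Hence $[\Delta:\Delta\cap B^\times]\leq c$.

By Kronecker's theorem, an element of $\Delta\cap B^\times$ is determined, up to boundedly many roots of unity, by its valuations at the at most $d$ places of $B$ above $\ell$. Applying this to the elements $\gamma_j^{-1}\gamma_i$ gives $r\leq c(m+1)^d$. This contradicts $r\geq\ell^{m-c}/\deg Y$ for some $m$ with $\ell^m\leq(\ell\deg Y)^c$. Fix that $m$.

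By Step 1, the image of $\Delta$ in $\GL(\fl)$ is not virtually abelian either. Otherwise a subgroup of finite index in $\Delta$ would have finite commutator subgroup, and the identity component of its Zariski closure would be commutative.

\emph{Step 3: a congruence.} Let $\fl$ be anisotropic at $q$. By the classification over local fields \cite[Theorem 6.5]{PR}, $\Aut(\fl_{\Q_q})$ has a subgroup of bounded index of the form $\prod D_j^\times/E_j^\times$. Here $D_j$ is a central division algebra of bounded degree over a $q$-adic field $E_j$. The image of $\prod\Ok_{D_j}^\times$ also has bounded index, and its commutator subgroup is contained in a pro-$q$ group. So there is an integer $e\leq c$, independent of $q$, such that for all $a,b\in\Delta$ the rational number
\[
\tau(a,b)=\dim\fl-\tr\big([a^e,b^e]\,\big|\,\fl\big)
\]
is divisible by $q$.

Since $I(\R)$ is compact, $0\leq\tau\leq2\dim\fl$, and $\tau(a,b)=0$ only if $[a^e,b^e]$ acts trivially on $\fl$. The $e$-th power map on a connected algebraic group is dominant, so Step 2 shows that $\tau$ is not identically zero.

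The function $\tau$ is a matrix coefficient of a representation of $\Delta\times\Delta$ of dimension at most $c$. In that representation, the spans of the translates of a vector by words of length at most $j$ increase strictly until they stabilize. Hence $\tau(a,b)\neq0$ for some words $a,b$ of length at most $c$ in the $\gamma_i^{\pm1}$. The denominator of this number is a power of $\ell$ not exceeding $\ell^{c(m+1)}$. Its numerator is therefore at most $(\ell\deg Y)^c$, and is divisible by every anisotropic prime.
\end{proof}

\section{Homogeneous subvarieties}

In this section we prove Theorem \ref{main}. Throughout, $\tZ\subset\tX$ are sheets through a supersingular point $\ty$. All groups $L(\cdot)$ are formed at $\ty$, so they are subgroups of the same group $I$.

\begin{prop}\label{allprimes}
There is a hypersurface $D\not\supset X$ of degree at most $(2\deg X)^c$, depending only on $X$, such that $L(\tZ)\subset L(\tX)$ whenever $Z\not\subset D$.
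\end{prop}

\begin{proof}
Suppose that $L(\tZ)\not\subset L(\tX)$. Consider triples $(\tZ',L_1,\ell)$ in which $\tZ\subset\tZ'\subset\tX$ is a sheet, $L_1$ is a $\Q$-simple factor of $L(\tZ')$ not contained in $L(\tX)$, and $L_1$ is isotropic at $\ell\neq p$. Such triples exist. Choose one with $\ell$ minimal.

The intersection $\Lie L_1\cap\Lie L(\tX)$ contains no nonzero ideal of $\Lie L_1$. The largest ideal contained in a subspace is defined by linear equations, so the same is true over $\Q_\ell$. Hence $\f_\ell(\tZ')\not\subset\f_\ell(\tX)$, and Theorem \ref{oneprime} gives $Z\subset Z'\subset D_\ell$.

Apply Corollary \ref{descent} to $\tZ'$. We obtain $\tZ'\subset\tY\subset\tX$ with $\deg Y\leq(\ell\deg X)^c$ and $\f_\ell(\tY)\not\subset\f_\ell(\tX)$. By Proposition \ref{arith}, some $\Q$-simple factor $L_2$ of $L(\tY)$ is isotropic at $\ell$ and not contained in $L(\tX)$. By minimality, $L_2$ is anisotropic at every prime $q<\ell$ other than $p$. Proposition \ref{aniso} gives
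\[
\prod_{q<\ell,\ q\neq p}q\leq(\ell\deg X)^c.
\]
Chebyshev's estimate now yields $\ell\leq c\log(2\deg X)$. Take for $D$ the union of the $D_\ell$ in this range.
\end{proof}

Let $X^0\subset X$ be the open subset on which the Newton polygon is the generic one.

\begin{prop}\label{slopes}
If $Z$ meets $X^0$, then $\m_\ell(\tZ)$ generates $\m_\ell(\tX)$ as an ideal.
\end{prop}

\begin{proof}
Let $\fa$ be the sum of the simple factors of $\m_\ell(\tX)$ in which $\m_\ell(\tZ)$ has zero image. It defines a lisse subsheaf of $\End(V_\ell A)$ on the normalization $X^\nu$, where $A$ is the universal abelian scheme. Lift the generic point of $\tZ$ to the normalization of $\tX$, and let $Z'\subset X^\nu$ be the closure of its image. We may assume that everything is defined over a finite field.

On the normalization of $Z'$, the sheaf $\fa$ has finite geometric monodromy. At a supersingular point a power of Frobenius is scalar, so the arithmetic monodromy is finite too. Thus the Frobenius eigenvalues on $\fa$ at a point $z\in Z'$ above $X^0$ are roots of unity.

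Let $x\in X^\nu$ be any closed point above $X^0$. Join $x$ to $z$ by a map from a smooth connected curve lying over $X^0$. Fix a $p$-adic valuation on $\overline\Q$. On this curve, the semisimplifications of $\fa$ and $\End(V_\ell A)/\fa$ have crystalline companions \cite{Abe}. So their Newton polygons can only rise under specialization \cite[2.3.1]{Ka}. The Newton polygon of their sum is constant, hence both are constant.

The eigenvalues on $\fa$ at $x$ are therefore units at all places above $p$. They are quotients of Frobenius eigenvalues of $A_x$, so they are units at the other finite places and all their conjugates have modulus one. Hence they are roots of unity, of degree at most $4g^2$. By the Chebotarev theorem, the monodromy of $X^\nu$ on $\fa$ has finite exponent. So $\m_\ell(\tX)$ acts trivially on its ideal $\fa$, and $\fa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
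Add a hypersurface of bounded degree to the $D$ of Proposition \ref{allprimes}, so that it contains $X\smallsetminus X^0$ but not $X$. Let $Z\subset X$ be homogeneous, meet the supersingular locus, and not lie in $D$. Choose $\ty\in\tZ\subset\tX$ as above, and $\ell$ with $\m_\ell(\tZ)=\f_\ell(\tZ)$. Since $L(\tZ)\subset L(\tX)$, we have $\m_\ell(\tZ)\subset\f_\ell(\tX)$. The latter is an ideal of $\m_\ell(\tX)$, so it equals $\m_\ell(\tX)$ by Proposition \ref{slopes}. This proves (1).

For (2), we may assume that $X$ meets the supersingular locus. If $X$ is homogeneous there is nothing to prove. Otherwise all the subvarieties in question lie in components of $X\cap D$, and we conclude by B\'ezout's theorem and induction on the dimension.

For (3), take $L=L(\tX)$. Proposition \ref{arith} gives $\f_\ell(\tX)\subset\Lie L_{\Q_\ell}\subset\m_\ell(\tX)$ for every $\ell\neq p$. The second inclusion is an equality for one $\ell$. By \S\ref{monodromy} it is an equality for all.
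\end{proof}

\section{Applications to Shimura varieties}

\subsection{}
Let $\mathscr A/W(k)$ be the Siegel moduli scheme with special fibre $S$. Fix embeddings of $\overline\Q$ into $\mathbb C$ and into an algebraic closure of $W(k)[1/p]$. A Shimura subvariety $\cS$ of the generic fibre is the image of a Hermitian subdomain $\mathcal D$ of Siegel space, attached to a Shimura subdatum with generic Mumford--Tate group $H\subset\GSp(V)$.

The images of $\mathcal D$ at all prime-to-$p$ levels define an irreducible component $\widetilde\cS$ of the preimage of $\cS$ in the tower. Let $H^{\scn}$ be the simply connected cover of $H^{\der}$. By strong approximation, $H^{\scn}(\Ap)$ preserves $\widetilde\cS$. If $K_H\subset H^{\scn}(\Ap)$ is the preimage of $K$, then the image of $K_H$ has finite index in the stabilizer of $\widetilde\cS$ in $K$.

Let $E$ be a sufficiently large finite extension of $W(k)[1/p]$. Let $\cT$ and $\tT$ be the normalizations of the closures of $\cS$ and $\widetilde\cS$ over $\Ok_E$. Then $\cT$ is finite over $\mathscr A_{\Ok_E}$, the map $\tT\to\cT$ is a pro-\'etale torsor under the stabilizer just mentioned, and $H^{\scn}(\Ap)$ acts on $\tT$.

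\begin{definition}
A subvariety $Z\subset S$ is \emph{special} if, for some $\cS$, it is the image of an irreducible component of a closed $H^{\scn}(\Ap)$-stable subset $W\subset\tT_k$. We then write $\tZ\subset\tS$ for the image of this component. We say that $Z$ is \emph{strongly special} if one can arrange that $H=\Gm\cdot H^{\der}$ and $\m_\ell(\tZ)=\Lie H^{\der}_{\Q_\ell}$.
\end{definition}

\begin{prop}\label{specialhom}
Let $Z$ be special, and suppose that $H^{\der}_{\Q_\ell}$ has no anisotropic simple factor. Then $\m_\ell(\tZ)$ is an ideal of $\Lie H^{\der}_{\Q_\ell}$ and equals $\f_\ell(\tZ)$. In particular every special subvariety is homogeneous.
\end{prop}

\begin{proof}
The quotient $W/K_H$ is of finite type, so $K_H$ has finitely many orbits on the components of $W$. Hence the stabilizer $\Delta$ of our component is cocompact in $H^{\scn}(\Ap)$. It normalizes $\m_\ell(\tZ)\subset\Lie H^{\der}_{\Q_\ell}$, by Lemma \ref{structure}(1).

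The normalizer of this semisimple subalgebra in $H^{\der}_{\Q_\ell}$ is reductive. By Lemma \ref{borel} its Lie algebra contains every nilpotent element, so $\m_\ell(\tZ)$ is an ideal. Finally, $\Delta$ acts unboundedly on each simple factor, so $\f'=0$ in Lemma \ref{structure}(2).
\end{proof}

Combining this with Theorem \ref{oneprime} gives a statement with no reference to supersingular points.

\begin{cor}\label{noss}
Fix $\ell\neq p$. Suppose that $X$ contains a Zariski dense set of special subvarieties with infinite monodromy, whose groups $H^{\der}_{\Q_\ell}$ have no anisotropic simple factor. Then $\f_\ell(\tX)\neq0$. In particular, if $\m_\ell(\tX)$ is simple, then $X$ is homogeneous.
\end{cor}

\subsection{}
To construct the Shimura subvariety of Theorem \ref{shimura} we need the rationality conjecture of Milne \cite[4.1]{Mi}, proved in the recent preprint \cite{OAI}. It is used nowhere else in the paper. It states that, for an abelian variety over $\overline\Q$ with good reduction, the specialization of a Hodge class pairs with any product of divisor classes of complementary degree to give a rational number independent of $\ell$.

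If the reduction $A$ is supersingular, then $\End^0(A)^{\otimes m}$ is a $\Q$-structure on $\End(V^pA)^{\otimes m}$. It is spanned by products of divisor classes on $A^{2m}$, and it is self-dual for the trace pairing. So the statement has the following consequence.

\begin{itemize}
\item[(R)] Let $B/\overline\Q$ have supersingular reduction $A$. Then every Hodge class in $\End(H_1(B,\Q))^{\otimes m}$ specializes to an element of $\End^0(A)^{\otimes m}\subset\End(V^pA)^{\otimes m}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{shimura}]
Choose one of the given subvarieties $Z$ which lies neither in $D$ nor in the singular locus of $X$. Let $\cS$ and $H$ be attached to it, and choose $\ty\in\tZ\subset\tX$ with $\ty$ supersingular. By Theorem \ref{main}, $X$ is homogeneous. Put $L=L(\tX)$. By Proposition \ref{slopes}, $H^{\der}_{\Q_\ell}$ generates $L_{\Q_\ell}$ as a normal subgroup.

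\emph{Step 1: the Shimura datum.} An $H$-invariant tensor $s\in\End(V)^{\otimes m}$ defines a family of Hodge classes on $\widetilde\cS$, with \'etale realization $\eta(s)$. Apply (R) at a $\overline\Q$-point of $\widetilde\cS$ lifting $\ty$. We find that $\eta$ maps $(\End(V)^{\otimes m})^H$ into $\End^0(A_y)^{\otimes m}$.

An $L$-invariant element of $\End^0(A_y)^{\otimes m}$ is fixed by $H_{\Q_\ell}=\Gm\cdot H^{\der}_{\Q_\ell}$. It therefore lies in the $\Q_\ell$-span of this image, and hence in the image itself. So there are $H$-invariant tensors $s_\alpha$ on $V$ whose stabilizer $H'\subset\GSp(V)$ is identified with $\Gm\cdot L$ over $\Ap$.

The reductive $\Q$-group $H'$ contains $H$, and $H^{\der}$ generates $H'^{\der}$ as a normal subgroup. Thus $H'$ is the generic Mumford--Tate group of a Shimura subvariety $\cS'\supset\cS$. Let $\cT'$ and $\tT'$ be its models.

The preimage $W$ of $\tX$ in $\tT'_k$ is stable under $H'^{\scn}(\Ap)$. Choose a component of $W$ whose image $\tY$ contains $\tZ$. For suitable $\ell$, Proposition \ref{specialhom} shows that $\m_\ell(\tY)$ is an ideal of $\Lie L_{\Q_\ell}$. It contains $\m_\ell(\tZ)$, so
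\begin{equation}\label{same}
\m_\ell(\tY)=\m_\ell(\tX).
\end{equation}
We now pass to any finite level so deep that the $\ell$-adic monodromy groups of $X$ and $\cS'$ lie in $L(\Q_\ell)$. We keep the same notation for the objects at that level.

\emph{Step 2: crystalline tensors on $X$.} Blow up $\cT'$ along the chosen subvariety above $Y$, and apply de Jong's theorem on semistable alterations \cite[6.5]{dJ}. After enlarging $E$ and passing to an open subset, we obtain a smooth $\Ok_E$-scheme $\mathscr U\to\cT'$ whose special fibre is connected and dominates $Y$. Since $Y\supset Z$, we may assume that $\mathscr U_k$ maps to the smooth locus $X^1$ of $X^0$.

The de Rham realizations of the $s_\alpha$ on $\mathscr U$ are horizontal. Their fibres are Frobenius-invariant crystalline classes, by the theorem of Blasius and Wintenberger \cite{Bl}. So they define Frobenius-invariant tensors $s_{\alpha,0}$ in the convergent isocrystal $\D(A)$ on $\mathscr U_k$. These are overconvergent, because restriction from overconvergent to convergent $F$-isocrystals is fully faithful \cite{Ke}.

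By \eqref{same}, the $\ell$-adic monodromy groups of $\mathscr U_k$ and $X^1$ have the same invariant tensors. By \S\ref{monodromy}, the injective pullback map on horizontal crystalline tensors is therefore bijective. Hence the $s_{\alpha,0}$ come from Frobenius-invariant horizontal tensors on $X^1$.

\emph{Step 3: the Hodge locus.} Choose $\tilde x\in\mathscr U(\Ok_E)$. Let $B$ be its abelian scheme and $x\in X^1(k)$ its reduction. On the residue disc of $x$ in $\mathscr A$, the Gauss--Manin connection identifies de Rham cohomology with the constant bundle on $\D(A_x)[1/p]$. Let $\mathcal H$ be the closed analytic subspace on which the constant tensors $s_{\alpha,0,x}$ lie in $\Fil^0$.

Let $\mathcal V$ be the connected component through the image of $\tilde x$ of the preimage of this disc in $\cT'_E$. It is smooth, and its map to the disc is finite and unramified. By horizontality it maps to $\mathcal H$.

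At a point of its image, the Hodge filtration is split by a cocharacter fixing the tensors. A tangent vector to the disc is an element $v\in\Lie\GSp$ of weight $-1$ for this cocharacter. It is tangent to $\mathcal H$ only if the tensors $v\cdot s_\alpha$, which have weight $-1$, lie in $\Fil^0$. This forces $v\in\Lie H'$. So the tangent space of $\mathcal H$ has dimension at most $\dim\mathcal V$. It follows that $\mathcal V\to\mathcal H$ is finite \'etale, and its image is open and closed.

\emph{Step 4: the Serre--Tate lift.} Let $R=k[[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}]]$ be the completed perfection of $\widehat\Ok_{X,x}$. Over a normal noetherian base, a $p$-divisible group with constant Newton polygon is isogenous to a completely slope divisible one, and such a group becomes constant over $R$ \cite{OZ}. So there is a quasi-isogeny
\[
\iota:A_x[p^\infty]_R\longrightarrow A[p^\infty]_R,
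\]
which we normalize to be the identity at the closed point. Homomorphisms between constant $p$-divisible groups over the perfect domain $R$ are constant, so $\iota$ respects polarizations. We obtain a principally polarized abelian scheme $A'/R$ which is $p$-power isogenous to $A_R$, has special fibre $A_x$, and satisfies $A'[p^\infty]=A_x[p^\infty]_R$.

Put $\mathcal R=W(R)\otimes_{W(k)}\Ok_E$. By the Serre--Tate theorem, $B[p^\infty]_{\mathcal R}$ determines a lift of $A'$ to $\mathcal R$. This gives a map from the generic fibre of $\operatorname{Spf}\mathcal R$ to the residue disc, sending the origin to $B$. We claim that it factors through $\mathcal H$.

Let $\mathcal R\to\Ok_C$ be a point, with $C$ complete and algebraically closed. Over $\Ok_C/p$ there are two quasi-isogenies from $A_x[p^\infty]$ to $A[p^\infty]$. The first is $\iota$, and under it the Hodge filtration of our point is that of $B$. The second comes from rigidity over the infinitesimal neighbourhoods of $x$ in $X$, and it gives the trivialization used in Step 3.

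Both carry $s_{\alpha,0,x}$ to $s_{\alpha,0}$. For the second, this is horizontality on $X^1$. For the first, it holds because Frobenius-invariant tensors in $\D(A_x)\otimes W(R)[1/p]$ are constant, by Dieudonn\'e--Manin. Since the $s_{\alpha,0,x}$ lie in $\Fil^0$ for $B$, the claim follows.

The geometric generic fibre of $\operatorname{Spf}\mathcal R$ is an increasing union of perfectoid polydiscs, so it is connected. By Step 3 it maps to $\cS'$. Hence the equations of the closure of $\cS'$ vanish in $\mathcal R$, and $A'$ is an $R$-point of the reduction of $\cS'$. Since $\operatorname{Spec}R\to X$ is dominant, this proves the first assertion.

Finally, suppose that $X$ is generically contained in a central leaf. Leaves are closed in their Newton strata \cite{Oo2}, so $X^0$ lies in the leaf. Over the perfection of a leaf, the isomorphisms with the constant polarized $p$-divisible group form a pro-\'etale torsor \cite[\S4.3]{CS}. We may therefore take $\iota$ to be an isomorphism, so that $A'=A_R$. Thus $X$ lies in the image of $\cT'_k$ at every sufficiently deep level. Hence $\tX$ is the image of a component of $W$, and $X$ is strongly special.
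\end{proof}

\subsection{}
Step 1 used the fact that the connected centre of $H$ consists of scalars. The following example has one constant CM factor.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $E_0/k$ be a supersingular elliptic curve, and put $Q=\End^0(E_0)$. The sum of two copies of the norm form of $Q$ is a positive definite threefold Pfister form over $\Q$, so it is a sum of eight squares. Left multiplication thus gives an embedding $Q\to M_8(\Q)$ which takes conjugation to transposition.

Let $Z\subset S$ be a curve parametrizing the products $E^8\times E_0$, with $E$ a varying elliptic curve. It is special, since $E_0$ has a CM lift. An order $\Ok\subset Q$ acts on this family, through $M_8(\Z)$ on the first factor and naturally on the second. The Rosati involution induces conjugation on $Q$.

Choose a supersingular point $\ty\in\tZ$, and let $J$ be the identity component of the centralizer of $Q$ in $I$. For $\ell\neq p$ the algebra $Q$ splits, so $V_{\Q_\ell}=\Q_\ell^2\otimes V'$ with $V'$ a quadratic space of dimension $9$. We have $J_{\Q_\ell}=\mathrm{SO}(V')$. The group $\Gamma_0=J(\Q)\cap U$ is Zariski dense in $J$.

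The sheets $\tZ\gamma$, for $\gamma\in\Gamma_0$, all pass through $\ty$, and their images are special curves. The closure of their union has finitely many components. To see this, take the components of the closure of their images in $S$. By Lemma \ref{sheets}(1), only finitely many sheets over these components pass through $\ty$. In each of these sheets, either the curves it contains are dense, or we apply induction on the dimension.

Let $\tX$ be one of the components. Then $X$ contains a dense set of our curves, and its generic $p$-rank is $8$. A subgroup of finite index in $\Gamma_0$ preserves $\tX$, so $J$ normalizes $\m_\ell(\tX)$. This algebra contains some $\m_\ell(\tZ\gamma)$, which is a nonzero subalgebra of the simple algebra $\mathfrak{so}(V')$. Hence $\m_\ell(\tX)\supset\mathfrak{so}(V')$.

Since $\Gamma_0$ commutes with $\Ok$, every point of every curve $\pi(\tZ\gamma)$ carries an $\Ok$-action on which the Rosati involution is conjugation. Such actions are parametrized by a scheme finite over $S$. So the geometric generic point of $X$ carries one, and $\dim\m_\ell(\tX)\leq\dim\mathfrak{so}_9$. Therefore, for every $\ell\neq p$, the algebra $\m_\ell(\tX)$ equals $\mathfrak{so}(V')$ and acts through two copies of its standard representation.

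On the other hand, for suitable $\ell$ the monodromy algebra of a special subvariety is an ideal of some $\Lie H^{\der}_{\Q_\ell}$, by Proposition \ref{specialhom}. By Satake's classification \cite[\S1.3]{De1}, a factor of type $B_4$ of such an algebra acts only through spin and trivial representations. The monodromy representation is an isogeny invariant, so the theorem follows.
\end{proof}

\end{document}
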